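\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{ques}{Question}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ii}{\textup{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathbf{m}}

\begin{document}

\title[Optimal regularity of degenerate Herman rings]{The optimal regularity of degenerate Herman rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

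\begin{abstract}
We prove that an analytic Jordan curve which a rational map sends homeomorphically onto itself is a circle or lies in a rotation domain. Thus rational maps have no analytic degenerate Herman rings, which settles a question of Eremenko. We also show that analyticity is the exact threshold: in every degree $d\geqslant 3$ there are degenerate Herman rings in each Denjoy--Carleman class larger than the analytic one, including the quasianalytic classes.

In contrast, every non-circular ellipse is a degenerate Herman ring of a transcendental meromorphic function, with any prescribed irrational rotation number.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

Fatou closed his memoir \cite{Fat20} by proposing the study of analytic curves invariant under a rational map. Two kinds of such Jordan curves are classical: circles, and the level curves of the linearizing coordinate in a \textit{rotation domain}, that is, in a Siegel disk or a Herman ring. Azarina proved that entire functions have no others in $\C$ \cite{Aza89}. Rational maps do have others, as shown by Eremenko \cite{Ere12} and M\"uller \cite{Mul15}, but in those examples the map is not injective on the curve.

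In this paper, iterated rational maps have degree at least two, and circles are circles on the Riemann sphere $\EC$. A Jordan curve is \textit{analytic} if it is the image of a real-analytic embedding (an injective immersion) of $\R/\Z$. We follow \cite{Ere20} and \cite{Yan22} for the next notion.

\begin{defi}
Let $f$ be a rational or transcendental meromorphic function. A \textit{degenerate Herman ring} of $f$ is an invariant Jordan curve $\gamma$ in the Julia set $J(f)$ such that $f|_\gamma$ is conjugate to an irrational rotation, and $\gamma$ is neither a circle nor a boundary component of a rotation domain.
\end{defi}

Yang \cite{Yan22} constructed cubic rational maps with a $C^\infty$ degenerate Herman ring. He started from the smooth Siegel disks of Avila, Buff and Ch\'eritat \cite{ABC04}, and used an area estimate for quadratic Julia sets which rests on near-parabolic renormalization. Lim \cite{Lim23} obtained degenerate Herman rings with rotation numbers of bounded type as limits of Herman rings. His curves are quasicircles through critical points.

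\subsection{Main results}

These constructions leave open the following question from \cite[p.\,263]{Ere12}, which is also singled out in \cite[\S 1.2]{Yan22}.

\begin{ques}[Eremenko]
Can a rational map send an analytic Jordan curve homeomorphically onto itself, if the curve meets the Julia set and is not a circle?
\end{ques}

We answer it, and determine how regular a degenerate Herman ring can be. Let $\mm=(m_k)_{k\geqslant 1}$ be a non-decreasing sequence of positive numbers. A Jordan curve is \textit{of class $\mm$} if, up to a M\"obius map, it is the image of a $C^\infty$-embedding $h:\R/\Z\to\C$ such that for some $C>0$,
\[
\sup|h^{(k)}|\leqslant k!\,(Cm_k)^k\qquad\text{for all }k\geqslant 1.
\]
These are the Denjoy--Carleman classes. Bounded sequences give the analytic curves, $m_k=k^{s-1}$ gives the Gevrey class of order $s>1$, and $m_k=\log(k+1)$ or any slower sequence gives a quasianalytic class.

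\begin{thmx}\label{thm:A}
There exists a rational map of degree $d$ with a degenerate Herman ring of class $\mm$ if and only if $d\geqslant 3$ and $m_k\to\infty$.
\end{thmx}

In our examples the conjugacy to the rotation is itself of class $\mm$. The necessity of $m_k\to\infty$ comes from the negative answer to Eremenko's question, which holds with no assumption on rotation number, orientation or critical points.

\begin{thmx}\label{thm:B}
Suppose a rational map $f$ sends an analytic Jordan curve $\gamma$ homeomorphically onto itself. Then $\gamma$ is a circle or a level curve in a rotation domain of $f$. Moreover, no degenerate Herman ring of a rational map contains an analytic arc.
\end{thmx}

Two special cases concern curves given by semiconjugacies. M\"uller \cite{Mul15} ruled out counterexamples of the form $f=u\circ v$, where $v\circ u$ is real and $u$ embeds $\R\cup\{\infty\}$ onto $\gamma$. Sun \cite{Sun26} showed that for polynomials other than power and Chebyshev maps, curves coming from a rational semiconjugacy with a real map lie in circles.

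On the way we prove that \textit{every} invariant analytic Jordan curve meeting the Julia set lies in a real algebraic curve, unless $f$ is a Latt\`es map (Theorem \ref{thm:algebraic}). Eremenko \cite{Ere12} had proved this when $f|_\gamma$ is not a homeomorphism and has a repelling cycle, under a further hypothesis.

Theorem \ref{thm:B} fails for transcendental functions. The following statement solves \cite[Problem 3]{Yan22}, and also \cite[Problem 1]{Yan22} within that class of maps.

\begin{thmx}\label{thm:C}
For every non-circular ellipse $E$ and every irrational $\alpha$, there is a transcendental meromorphic function on $\C$ for which $E$ is a degenerate Herman ring with rotation number $\alpha$.
\end{thmx}

\subsection{Idea of the proofs}

For the existence part of Theorem \ref{thm:A}, we follow the general plan of \cite{Yan22}: the modulus of a Herman ring is driven to zero by successive perturbations, while one invariant curve converges. That such schemes allow any regularity short of analytic was observed for Siegel disks in \cite{Avi03} and \cite{BC07}. Our perturbation step is different from that of \cite{Yan22}. We work directly in a family of degree $d$, and shrink the ring by a maximality argument, in the spirit of Avila's use of semicontinuity \cite{Avi03}. A priori only one side of the ring shrinks. We then use Shishikura's Herman-to-Siegel surgery \cite{Shi87} to show that the two sides shrink by comparable amounts. This needs only compactness of the surgery, not its continuity, so no area estimate or renormalization is involved.

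For Theorem \ref{thm:B}, we continue the graph of the Schwarz function of $\gamma$ as far as possible in $\EC\times\EC$. The map $(f,\overline f)$ acts on the resulting Riemann surface. If the surface is hyperbolic, then $\gamma$ lies in the Fatou set. Otherwise we show that it is a sphere, so that $f$ is a rational quotient of a map preserving the unit circle. Related ways of globalizing a local conjugacy appear in \cite{BE07}, \cite{Ino11} and \cite{Ere12}. They start from a repelling point or a polynomial-like restriction, and neither is available here.

It remains to prove that the quotient map has degree one. We use a parity lemma of M\"uller \cite{Mul15} and Galois covers, as in Pakovich's work on semiconjugacies \cite{Pak16}, \cite{Pak20}, to reduce this to a statement on finite subgroups of $O(3)$. That statement holds because any two great circles meet.

We use the basic theory of Fatou and Julia sets as in \cite{Mil06}.

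\section{Perturbation lemma and Herman-to-Siegel surgery}\label{sec:perturb}

In this section, we construct Herman rings in each degree $d\geqslant 3$, and show that an arbitrarily small perturbation can shrink them from both sides by a definite factor.

For an interval $I$, we denote by $|I|$ its length, by $I_\delta$ its open $\delta$-neighborhood, and put $\A_I:=\{\zeta\in\C^*:\log|\zeta|\in I\}$. We write $\D_r:=\{|\zeta|<r\}$, $\T_r:=\partial\D_r$, $\T:=\T_1$, $R_\alpha(\zeta):=e^{2\pi\ii\alpha}\zeta$ and $D:=\zeta\frac{d}{d\zeta}$. The constant term of a Laurent series $v$ is denoted by $\langle v\rangle$.

\subsection{A linearization lemma}

We need Arnold's theorem with a smallness condition which is linear in the constant $\sigma\in(0,1]$ of the inequality
\begin{equation}\label{equ:dioph}
|e^{2\pi\ii k\alpha}-1|\geqslant \sigma/|k|\qquad\text{for all }k\in\Z\setminus\{0\}.
\end{equation}
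We include a proof. The device of differentiating the equation to compensate for the small divisors is due to Herman \cite{Her85}.

\begin{lem}\label{lem:KAM}
For each $\delta>0$ there is $C>1$ with the following property. Let $I$ be a bounded open interval, let $y_0\in I$, and let $\alpha$ satisfy \eqref{equ:dioph}. Let $v$ be holomorphic in $\A_{I_\delta}$ with $|v|\leqslant\eta\leqslant\sigma/C$. Then there exist $\mu\in\C$ and a univalent map $\xi(\zeta)=\zeta e^{u(\zeta)}$ from $\A_I$ to $\A_{I_\delta}$ such that $u(e^{y_0})=0$ and
\[
u\circ R_\alpha-u=v\circ\xi-\mu,\qquad |u|+|Du|\leqslant C\eta/\sigma,\qquad |\mu-\langle v\rangle|\leqslant C\eta^2/\sigma .
\]
If $v$ depends holomorphically on a parameter, then so does $\mu$.
\end{lem}

\begin{proof}
By rescaling we assume that $y_0=0$. Implicit constants depend only on $\delta$, and $C$ is taken large compared with them. We work in the Banach algebra of Laurent series $w=\sum w_k\zeta^k$ with finite norm
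\[
\|w\|:=\sum_k|w_k|\,\omega_k,\qquad\text{where }\omega_k:=\sup_{\A_I}|\zeta^k|\geqslant 1 .
\]
For small $w$ with $\langle w\rangle=0$, define $u$ by $1+Du=e^w/\langle e^w\rangle$ and $u(1)=0$, and put $\xi:=\zeta e^u$. Then $\|u\|\leqslant 2\|Du\|=O(\|w\|)$. Fix a small $r=r(\delta)>0$ such that $\|w\|<r$ implies $\|u\|\leqslant\delta/4$ and $\|Du\|\leqslant 1/2$. Then $\xi$ is univalent, since in the logarithmic coordinate it is a $\frac12$-Lipschitz perturbation of the identity.

Let $g:=\log(1+Dv)$. By Cauchy's estimates, $Dg=\sum b_k\zeta^k$ is $O(\eta)$ in $\A_{I_{\delta/2}}$, so $|b_k|\omega_k=O(\eta e^{-|k|\delta/2})$. Hence
\[
\|D(g\circ\xi)\|=\Big\|(1+Du)\sum_k b_k\zeta^ke^{ku}\Big\|=O(\eta).
\]
Let $\mathcal T w$ be the solution with zero constant term of
\[
(\mathcal Tw)\circ R_\alpha-\mathcal Tw=g\circ\xi-\langle g\circ\xi\rangle .
\]
By \eqref{equ:dioph}, $\|\mathcal Tw\|\leqslant\|D(g\circ\xi)\|/\sigma=O(\eta/\sigma)\leqslant r/8$. The map $\mathcal T$ is holomorphic in the ball $\|w\|<r$, so by Cauchy's estimate it is a $\frac14$-contraction of the ball $\|w\|\leqslant r/2$. Its fixed point satisfies $\|w\|=O(\eta/\sigma)$ and depends holomorphically on parameters. For this $w$, exponentiating gives a constant $c$ with
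\[
1+(Du)\circ R_\alpha=c\,\big(1+(Dv)\circ\xi\big)(1+Du)=c\,\big(1+D(u+v\circ\xi)\big).
\]
The constant terms show that $c=1$. Therefore $u\circ R_\alpha-u=v\circ\xi-\mu$ with $\mu=\langle v\circ\xi\rangle$. Finally, $|v\circ\xi-v|=O(\eta\|u\|)=O(\eta^2/\sigma)$.
\end{proof}

\begin{lem}\label{lem:arith}
For any irrational $\alpha$, there exist numbers $\alpha_n>\alpha$ satisfying \eqref{equ:dioph} with constants $\sigma_n\in(0,1]$, such that $(\alpha_n-\alpha)/\sigma_n\to0$.
\end{lem}

\begin{proof}
Let $q_n$ be the denominators of the convergents of $\alpha=[a_0;a_1,a_2,\ldots]$. For even $n\geqslant2$, put $\alpha_n:=[a_0;a_1,\ldots,a_{n-1},a_n+1,1,1,\ldots]$. Its $n$-th complete quotient exceeds that of $\alpha$ by less than $2$, so $0<\alpha_n-\alpha<2/q_n^2$. Its partial quotients of positive index are at most $q_n+1$, so $\operatorname{dist}(k\alpha_n,\Z)\geqslant 1/((q_n+3)|k|)\geqslant 1/(4q_n|k|)$. Thus we may take $\sigma_n:=1/q_n$.
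\end{proof}

\subsection{Marked rings and perturbations}

Fix $d\geqslant3$. For small $\eps>0$ and $\lambda\in\Lambda:=\{2/3<|\lambda|<3/2\}$, consider the rational map of degree $d$
\begin{equation}\label{equ:family}
f_\lambda(z):=\lambda z^2\,\frac{(1+\eps z)(1+\eps^2z)^{d-3}}{z+\ii\eps}.
\end{equation}
Both $0$ and $\infty$ are super-attracting fixed points. In the coordinates $w=\eps z$ and $w=\ii\eps/z$, the map becomes, respectively,
\[
f^+_\lambda(w)=\lambda w(1+w)\frac{(1+\eps w)^{d-3}}{1+\ii\eps^2/w},\qquad
f^-_\lambda(w)=\frac{\lambda^{-1}w(1+w)}{(1+\ii\eps^2/w)(1+\ii\eps^3/w)^{d-3}} .
\]
Fix a smooth function $\beta:\C\to[0,1]$ which equals $1$ for $|w|\leqslant10$ and $0$ for $|w|\geqslant 20$. Define
\[
g_\lambda^\pm(w):=\beta(w)f_\lambda^\pm(w)+(1-\beta(w))\lambda^{\pm1}w(1+w).
\]

\begin{lem}\label{lem:family}
If $\eps$ is small enough, then for all $\lambda\in\Lambda$:
\begin{enumerate}
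\item On $|w|\geqslant10$, the maps $g^\pm_\lambda$ are $2$-quasiregular and $|g_\lambda^\pm(w)|\geqslant2|w|$;
\item No circle separating $0$ from $\infty$ is invariant under $f_\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) As $\eps\to0$, $g^\pm_\lambda$ converges in $C^1$ on $10\leqslant|w|\leqslant20$ to $\lambda^{\pm1}w(1+w)$, uniformly in $\lambda$. On $|w|\geqslant10$, this polynomial has no critical point and has modulus at least $6|w|$.

(b) The rational function
\[
\frac{zf_\lambda'(z)}{f_\lambda(z)}=1+\frac{\ii\eps}{z+\ii\eps}+\frac{\eps z}{1+\eps z}+\frac{(d-3)\eps^2z}{1+\eps^2z}
\]
has degree $2$ if $d=3$, and degree $3$ otherwise. As $\eps\to0$, its zeros are asymptotic to $-2\ii\eps$, to $-1/(2\eps)$ and, if $d>3$, to $-2/((d-1)\eps^2)$. At these points $f_\lambda(z)/z$ tends to $2\lambda$, $\lambda/2$ and $\infty$, so none of them is fixed. Hence $0$ and $\infty$ are the only super-attracting fixed points.

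The reflection in an invariant circle commutes with $f_\lambda$, so it preserves $\{0,\infty\}$. If the circle separates these points, the reflection is $z\mapsto c/\overline z$ with $c>0$. It sends the zero $-1/\eps$ to a pole $-c\eps$. But the only finite pole is $-\ii\eps$.
\end{proof}

Let $\Omega:=\{\eps/10<|z|<10/\eps\}$. By Lemma \ref{lem:family}(a), $f_\lambda(\partial\Omega)$ is disjoint from $\overline\Omega$.

\begin{lem}\label{lem:extend}
Let $\lambda\in\Lambda$ and $\alpha\in\R$. Let $\chi:\A_{I'}\to\Omega$ be univalent, homotopic in $\C^*$ to the inclusion, and satisfy $f_\lambda\circ\chi=\chi\circ R_\alpha$. Then $\alpha$ is irrational, and $\chi$ extends to a conformal isomorphism from some $\A_I\supset\A_{I'}$ onto a Herman ring of $f_\lambda$ contained in $\Omega$. In particular, $|I|\leqslant 2\log(10/\eps)$.
\end{lem}

\begin{proof}
No iterate of $f_\lambda$ is the identity, so $\alpha$ is irrational. The image of $\chi$ lies in the Fatou set and is foliated by invariant Jordan curves, so it lies in a rotation domain. These curves separate $0$ from $\infty$, so the domain is a Herman ring. In a uniformizing coordinate of the ring, $\chi$ conjugates $R_\alpha$ to a rotation. Comparing Laurent coefficients, it has the form $c\zeta^{\pm1}$, which gives the extension. If the ring were not contained in $\Omega$, one of its invariant curves would lie in $\overline\Omega$ and touch $\partial\Omega$, which is impossible.
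\end{proof}

\begin{defi}
A quadruple $X=(\lambda,\alpha,\chi,I)$ as in the conclusion of Lemma \ref{lem:extend} is a \textit{marked ring}. A height $y\in I$ is \textit{good} if $e^{|y|}<1/(100\eps)$ and, near $\T_{e^y}$,
\[
\chi(\zeta)=\zeta e^{u(\zeta)}\quad\text{with}\quad|u|<1/10\quad\text{and}\quad|Du|<1/10 .
\]
For $I=(a,b)$, put $I^*:=[a+|I|/6,\,b-|I|/6]$. We call $X$ \textit{admissible} if all heights in $I^*$ are good.
\end{defi}

If $y$ is good, then
\begin{equation}\label{equ:radial}
\psi(\zeta):=\zeta\exp u\big(e^y\zeta/|\zeta|\big)
\end{equation}
is a $\frac1{10}$-Lipschitz perturbation of the identity in the logarithmic coordinate. Thus $\psi$ is a $2$-quasiconformal homeomorphism of $\C$. It equals $\chi$ on $\T_{e^y}$ and commutes with multiplication by positive numbers.

\begin{lem}\label{lem:start}
If $\eps$ is small enough, then there exists an admissible marked ring.
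\end{lem}

\begin{proof}
Let $L:=\log(1/\eps)$, $I':=(-0.9L,0.9L)$ and $\alpha:=(\sqrt5-1)/2$. The function $v(z):=\log(f_1(z)/z)$ is $O(\eps^{0.1})$ in $\A_{I'_1}$. Lemma \ref{lem:KAM} with $\delta=1$ gives $\mu$ and $\chi=\zeta e^u$ on $\A_{I'}$, where $\mu$, $u$ and $Du$ are $O(\eps^{0.1})$. With $\lambda:=e^{2\pi\ii\alpha-\mu}$ we have $f_\lambda\circ\chi=\chi\circ R_\alpha$. This extends to a marked ring with $I=(a,b)\supset I'$, and all heights in $I'$ are good.

The coefficient of $\zeta$ in $\chi$ and that of $\zeta^{-1}$ in $1/\chi$ have modulus at least $1/2$. Both functions are bounded by $10/\eps$, so $b$ and $-a$ are at most $L+\log20$. Hence $I^*\subset[5a/6,5b/6]\subset I'$ for small $\eps$.
\end{proof}

From now on, $\eps$ is fixed so that Lemmas \ref{lem:family} and \ref{lem:start} hold. The next lemma requires no arithmetic condition on $\alpha$.

\begin{lem}\label{lem:perturb}
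Let $(\lambda,\alpha,\chi,I)$ be a marked ring with a good height $y_0$, and let $I'\ni y_0$ be an open interval with closure in $I$. Then there are marked rings $(\lambda e^{t_n},\alpha_n,\chi_n,I_n)$ with
\[
\alpha<\alpha_n\to\alpha,\qquad|t_n|\leqslant10(\alpha_n-\alpha),\qquad I_n\supset I',\qquad\chi_n(e^{y_0})=\chi(e^{y_0}).
\]
\end{lem}

\begin{proof}
Choose $\delta>0$ such that the closure of $I'_\delta$ lies in $I$. For small $t\in\C$, we have in $\A_{I'_\delta}$
\[
\chi^{-1}\circ f_{\lambda e^t}\circ\chi(\zeta)=R_\alpha(\zeta)\,e^{v_t(\zeta)},\qquad\text{where } v_t=t\,\frac{\chi}{D\chi}\circ R_\alpha+O(t^2).
\]
At the good height, $\chi/D\chi=1/(1+Du)$. Hence $T:=\langle\chi/D\chi\rangle$ satisfies $|T|\geqslant8/9$.

Take $\alpha_n$ and $\sigma_n$ from Lemma \ref{lem:arith}, and put $\theta_n:=\alpha_n-\alpha=o(\sigma_n)$. For large $n$ and $|t|\leqslant 20\theta_n$, Lemma \ref{lem:KAM} applies to $I'$, $\alpha_n$ and $v_t$. It gives maps $\xi_{n,t}$ and a holomorphic function
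\[
\mu_n(t)=Tt+O(\theta_n^2/\sigma_n)=Tt+o(\theta_n).
\]
Since $10|T|>2\pi$, Rouch\'e's theorem gives $t_n$ with $|t_n|<10\theta_n$ and $\mu_n(t_n)=2\pi\ii\theta_n$. Then $\chi_n:=\chi\circ\xi_{n,t_n}$ conjugates $R_{\alpha_n}$ to $f_{\lambda e^{t_n}}$ on $\A_{I'}$, and Lemma \ref{lem:extend} applies.
\end{proof}

\subsection{Shrinking the ring from both sides}

Let $X_n=(\lambda_n,\alpha_n,\chi_n,I_n)$ and $X=(\lambda,\alpha,\chi,I)$ be marked rings, and let $I_\infty\subset I$ be a non-empty open interval. We say that $X_n\to X$ \textit{on} $I_\infty$ if $\lambda_n\to\lambda$, $\alpha_n\to\alpha$, the endpoints of $I_n$ tend to those of $I_\infty$, and $\chi_n\to\chi$ locally uniformly in $\A_{I_\infty}$.

\begin{lem}\label{lem:compare}
Suppose $X_n\to X$ on $I_\infty=(a',b')\subset I=(a,b)$, and $I_\infty$ contains a height $y$ which is good for $X$. Then
\[
\tfrac14(b-b')\leqslant a'-a\leqslant4(b-b').
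\]
\end{lem}

\begin{proof}
Let $P_\alpha(w):=e^{2\pi\ii\alpha}w+w^2$. If $P_\alpha$ has a Siegel disk $\Delta_\alpha$ at $0$, let $\ell_\alpha:\D_{r_\alpha}\to\Delta_\alpha$ be its linearizing map with $\ell_\alpha'(0)=1$. We compare both sides of the ring with this disk. Put $\rho:=e^y$ and let $b_n$ be the right endpoint of $I_n$. We may assume that $y$ is good for all $X_n$.

\medskip
\textbf{Step 1} (The surgery). We work in the coordinate $w=\eps z$. Let $\psi$ be as in \eqref{equ:radial}, and put
\[
\Psi:=\eps\psi,\qquad K:=\Psi(\overline\D_\rho),\qquad A^+:=\eps\chi(\A_{(y,b)}).
\]
Since $y$ is good, $\D_{90\eps^2}\subset K\subset\D_{1/90}$. In particular, $K$ contains the finite poles of $f^+_\lambda$ in its interior. Define
\[
G:=\Psi\circ R_\alpha\circ\Psi^{-1}\ \text{ on }K,\qquad G:=g_\lambda^+\ \text{ on }\C\setminus K .
\]
This is a quasiregular map of $\C$ of degree two, with $G(0)=G(-1)=0$. Define $K_n$, $A_n^+$ and $G_n$ from $X_n$ in the same way. Then $G_n\to G$ locally uniformly.

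Put on $K_n$ the image under $\Psi_n$ of the standard complex structure, and on $|w|>20$ the standard one. Pull these back by the iterates of $G_n$, and use the standard structure elsewhere, in particular on $A_n^+$. By Lemma \ref{lem:family}(a), an orbit visits $10<|w|<20$ at most once, and if it does so it never enters $K_n$. So we obtain an invariant structure with dilatation at most $2$. The measurable Riemann mapping theorem gives a $2$-quasiconformal map $\varphi_n:\C\to\C$, conformal in $A_n^+$, with
\[
\varphi_n\circ G_n=P_{\alpha_n}\circ\varphi_n,\qquad\varphi_n(0)=0,\qquad\varphi_n(-1)=-e^{2\pi\ii\alpha_n}.
\]
Along a subsequence, $\varphi_n$ converges to a $2$-quasiconformal map $\varphi$ with $\varphi\circ G=P_\alpha\circ\varphi$. We do not claim that $\varphi$ is conformal in all of $A^+$.

\medskip
\textbf{Step 2} (The Siegel disk). We claim that $\varphi(K\cup A^+)=\Delta_\alpha$. The left side is a bounded invariant domain containing $0$, so $\Delta_\alpha$ exists and contains it. The invariant Jordan curve $\varphi(\partial K)$ is then a level curve in $\Delta_\alpha$. The annulus $\varphi^{-1}(\Delta_\alpha)\setminus K$ is bounded and $G$-invariant. Hence it lies in $\D_{10}$, and $G=f_\lambda^+$ on it. It is thus a connected subset of the Fatou set of $f_\lambda^+$ which contains $A^+$ and avoids $K$, so it equals $A^+$. This proves the claim. In the same way, $\varphi_n(K_n\cup A_n^+)=\Delta_{\alpha_n}$.

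\medskip
\textbf{Step 3} (The lost annuli). The map $\ell_{\alpha_n}^{-1}\circ\varphi_n\circ(\eps\chi_n)$ is a conformal isomorphism from $\A_{(y,b_n)}$ onto a round annulus, sending the inner end to the inner end. So it is $\zeta\mapsto c_n\zeta$, with $|c_n|e^{b_n}=r_{\alpha_n}$. We have $r_{\alpha_n}\leqslant2$, while $\varphi_n(K_n)$, whose conformal radius is $|c_n|\rho$, contains a fixed neighborhood of $0$. Along a subsequence, $c_n\to c\neq0$ and $r_{\alpha_n}\to r':=|c|e^{b'}$.

Any limit of the univalent maps $\ell_{\alpha_n}$ linearizes $P_\alpha$ on $\D_{r'}$. Hence $r'\leqslant r_\alpha$ and $\ell_{\alpha_n}\to\ell_\alpha$ locally uniformly in $\D_{r'}$. Therefore the $2$-quasiconformal map $\ell_\alpha^{-1}\circ\varphi\circ(\eps\chi)$ equals $c\zeta$ on $\A_{(y,b')}$. By Step 2, it sends $\{e^{b'}\leqslant|\zeta|<e^b\}$ onto $\{r'\leqslant|\zeta|<r_\alpha\}$. Comparing moduli, we get
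\[
s/2\leqslant b-b'\leqslant2s,\qquad\text{where }s:=\log(r_\alpha/r')\geqslant0 .
\]

Now repeat the argument, along the same subsequence, with $f_\lambda^-$, $g_\lambda^-$ and the linearizing map $\ii\eps/\chi(1/\zeta)$. The rotation numbers become $-\alpha_n$ and $-\alpha$. By complex conjugation, $r_{-\alpha_n}=r_{\alpha_n}$ and $r_{-\alpha}=r_\alpha$. Hence $s/2\leqslant a'-a\leqslant2s$ with the same $s$.
\end{proof}

\begin{lem}\label{lem:shrink}
Let $X=(\lambda,\alpha,\chi,I)$ be admissible. Then there are admissible marked rings $X_n\to X$ on some $I_\infty$, such that $|I_n|\leqslant\frac45|I|$ and $I_n^*\subset I^*$.
\end{lem}

\begin{proof}
Let $y_0$ be the midpoint of $I$, and let $I'$ be the open interval with midpoint $y_0$ and length $|I|/2$. Take rational numbers $s_n$ decreasing to $\alpha$. Let $\mathcal K_n$ be the set of $(t,\alpha')\in\C\times[\alpha,s_n]$ with $|t|\leqslant10(\alpha'-\alpha)$, for which there is a marked ring $(\lambda e^t,\alpha',\xi,I_\xi)$ with
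\[
I_\xi\supset I'\quad\text{and}\quad\xi(e^{y_0})=\chi(e^{y_0}).
\]
This set contains $(0,\alpha)$. For large $n$ it is compact, by the theorems of Montel and Hurwitz and Lemma \ref{lem:extend}; limits of the maps $\xi$ are non-constant because they wind around $0$. Choose a point of $\mathcal K_n$ with the largest $\alpha'$, and let $X_n=(\lambda_n,\alpha_n,\chi_n,I_n)$ be a corresponding marked ring. Then $\alpha_n<s_n$, since $\alpha_n$ is irrational.

Clearly $\lambda_n\to\lambda$ and $\alpha_n\to\alpha$. Along a subsequence, $I_n$ tends to a bounded interval $I_\infty\supset I'$. Any limit of $\chi_n$ in $\A_{I_\infty}$ conjugates $R_\alpha$ to $f_\lambda$ and agrees with $\chi$ at $e^{y_0}$. So it agrees with $\chi$ on the $R_\alpha$-orbit of that point, and hence in $\A_{I'}$. By Lemma \ref{lem:extend}, $I_\infty\subset I$ and $X_n\to X$ on $I_\infty$. In particular, $y_0$ is good for $X_n$ when $n$ is large.

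If $I_n$ contained the closure of $I'$, then Lemma \ref{lem:perturb} applied to $X_n$ would give a point of $\mathcal K_n$ with a larger $\alpha'$. Thus $I_n$ shares an endpoint with $I'$. So does $I_\infty$, and therefore $|I_\infty|\leqslant\frac34|I|$.

By Lemma \ref{lem:compare}, each endpoint of $I$ has moved inward by at least $\frac15(|I|-|I_\infty|)$. Since $\frac15>\frac16$, the interval $I_\infty^*$ lies in the interior of $I^*$. For large $n$ we conclude that $|I_n|\leqslant\frac45|I|$, and that $I_n^*$ lies in a fixed compact subset of $I^*\cap I_\infty$. The convergence $\chi_n\to\chi$ then shows that $X_n$ is admissible.
\end{proof}

\section{Analytic curves and rigidity of semiconjugacies}\label{sec:analytic}

In this section, we first show that an invariant analytic Jordan curve meeting the Julia set comes from a semiconjugacy. Then we prove that the semiconjugacy is a M\"obius map when the dynamics on the curve is injective.

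\subsection{Continuation of the Schwarz function}

Let $\mathcal G$ be the set of germs of injective holomorphic maps $(\C,0)\to\EC\times\EC$, up to reparametrization. Equivalently, $\mathcal G$ is the set of irreducible germs of analytic curves in $\EC\times\EC$. Let $\iota:\mathcal G\to\EC\times\EC$ send a germ to its base point. Each injective representative $\phi$ defines a chart $t\mapsto[\phi(t+\cdot)]$. The resulting space is Hausdorff, since two different irreducible germs at a point meet only there. Its components are Riemann surfaces, the \textit{analytic configurations} of Weierstrass (see \cite[Chapter I]{Wey55}).

Every non-constant holomorphic germ into $\EC\times\EC$ factors through an injective one, which is unique up to reparametrization. Hence a non-constant holomorphic map $\phi$ from a Riemann surface to $\EC\times\EC$ has a \textit{unique} holomorphic lift $\widetilde\phi$ to $\mathcal G$ with $\iota\circ\widetilde\phi=\phi$. The same holds for anti-holomorphic maps.

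We shall need the following form of a well-known growth principle.

\begin{lem}\label{lem:growth}
Let $f$ be rational, and let $B:\C^*\to\C^*$ and $\Pi:\C^*\to\EC$ be non-constant holomorphic maps with $\Pi\circ B=f\circ\Pi$. Then $B(\zeta)=c\zeta^k$ for some $c\in\C^*$ and $k\in\Z\setminus\{0\}$.
\end{lem}

\begin{proof}
Otherwise $B$ has an essential singularity, say at $\infty$, and so does $1/B$. For large $\rho$ we then have $\max_{\T_\rho}|B|\geqslant\rho^3$ and $\min_{\T_\rho}|B|\leqslant\rho^{-3}$. Put $U_r:=\{1/r<|\zeta|<r\}$. We claim that for large $\rho$, the image under $B$ of $\{\rho/2<|\zeta|<2\rho\}$ contains $U_{\rho^2}$. If not, there are $\rho_n\to\infty$ and $w_n\in U_{\rho_n^2}$ such that the functions $B(\rho_n\zeta)/w_n$ omit $0$, $1$, $\infty$ in $U_2$. They form a normal family, yet their maximum modulus on $\T$ tends to $\infty$ and their minimum modulus tends to $0$. This is impossible.

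Consequently, for any $N$ and all large $r$, the map $B|_{U_r}$ takes each value in $U_r$ at least $N$ times. Let $a(r)\in(0,\infty)$ be the spherical area of $\Pi(U_r)$, counted with multiplicity. The area of $\Pi\circ B(U_r)$, counted in the same way, is at least $Na(r)$. That of $f\circ\Pi(U_r)$ is at most $M^2a(r)$, where $M$ is the spherical Lipschitz constant of $f$. Taking $N>M^2$ gives a contradiction.
\end{proof}

\begin{thm}\label{thm:algebraic}
Let $f$ be a rational map, and let $\gamma$ be an analytic Jordan curve with $f(\gamma)\subset\gamma$ and $\gamma\cap J(f)\neq\emptyset$. Put $\tau(\zeta):=1/\overline\zeta$.
\begin{enumerate}
\item Either $f$ is a Latt\`es map, or there exist rational maps $B$ and $\Pi$ such that
\begin{equation}\label{equ:semi}
\Pi\circ B=f\circ\Pi,\qquad B\circ\tau=\tau\circ B,\qquad \Pi|_\T\text{ is an embedding onto }\gamma .
\end{equation}
\item If $f|_\gamma$ is injective, then the second alternative holds, and one can arrange that $\iota:=(\Pi,\overline{\Pi\circ\tau})$ is injective outside a finite subset of $\EC$.
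\end{enumerate}
\end{thm}

\begin{proof}
Let $\chi$ be univalent in a symmetric annulus around $\T$, with $\chi(\T)=\gamma$. Let $j$ be the lift to $\mathcal G$ of
\[
\zeta\mapsto\Big(\chi(\zeta),\ \overline{\chi(1/\overline\zeta)}\Big),
\]
and let $S$ be the component of $\mathcal G$ containing $\Gamma:=j(\T)$. Let $\Pi:S\to\EC$ be the first coordinate of $\iota$. Since $\Pi\circ j=\chi$, the set $\Gamma$ is an analytic Jordan curve, and $\Pi$ maps a neighborhood of $\Gamma$ conformally onto a neighborhood of $\gamma$.

Put $\overline f(w):=\overline{f(\overline w)}$. The commuting maps $(z,w)\mapsto(f(z),\overline f(w))$ and $(z,w)\mapsto(\overline w,\overline z)$ lift to a holomorphic self-map $B$ and an anti-holomorphic involution $\tau_S$ of $\mathcal G$. By uniqueness of lifts, $B$ and $\tau_S$ commute. Also, near $\T$,
\[
B\circ j=j\circ(\chi^{-1}\circ f\circ\chi)\qquad\text{and}\qquad\tau_S\circ j=j\circ\tau .
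\]
Indeed, after composing with $\iota$ these identities hold on $\T$, and hence near $\T$. Thus $B$ and $\tau_S$ map $S$ to itself, $B(\Gamma)\subset\Gamma$, and $\tau_S$ fixes $\Gamma$ pointwise. Moreover, $\Pi\circ B=f\circ\Pi$ and $\iota=(\Pi,\overline{\Pi\circ\tau_S})$ on $S$. We go through the conformal types of $S$.

\smallskip
\textit{$S$ is hyperbolic.} By the Schwarz--Pick lemma, $B$ is $1$-Lipschitz for the hyperbolic metric. So it preserves a compact neighborhood of $\Gamma$, on which the maps $f^{\circ n}\circ\Pi=\Pi\circ B^{\circ n}$ are equicontinuous. Then $\gamma$ lies in the Fatou set, a contradiction.

\smallskip
\textit{$S$ is the plane.} This is impossible, since the fixed set of an anti-holomorphic involution of $\C$ is a line and cannot contain $\Gamma$.

\smallskip
\textit{$S$ is a torus.} Then $B$ is affine and $\deg B=\deg f\geqslant2$, so $f$ is a Latt\`es map. As $B$ expands lengths, it is not injective on $\Gamma$.

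\smallskip
\textit{$S$ is $\C^*$.} Since $\tau_S$ fixes a Jordan curve, we may assume that $\tau_S=\tau$ and $\Gamma=\T$. By Lemma \ref{lem:growth}, $B(\zeta)=c\zeta^k$. If $|k|=1$, then $B$ is an isometry of the flat cylinder, and $\gamma$ lies in the Fatou set as before. So $|k|\geqslant2$, and $B$ is not injective on $\Gamma$.

To obtain (a) in this case, let $\zeta_0$ be a fixed point of $B$. The periodic meromorphic function $L(w):=\Pi(\zeta_0e^w)$ satisfies $L(kw)=f(L(w))$. By a theorem of Ritt \cite{Rit22} (see also \cite{BE07}), a non-constant periodic meromorphic solution of such an equation is elliptic or is a rational function of an exponential $e^{aw}$. In the first case $f$ is a Latt\`es map. In the second, the period $2\pi\ii$ forces $a$ to be rational. Then $\Pi$ has limits at $0$ and $\infty$, so it is rational and \eqref{equ:semi} holds.

\smallskip
\textit{$S$ is the sphere.} Again we may assume that $\tau_S=\tau$ and $\Gamma=\T$, and \eqref{equ:semi} holds. Distinct points of $S$ are distinct germs of the algebraic curve $\iota(S)$. Hence $\iota$ is injective outside the preimage of the finite singular set of this curve.

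\smallskip
If $f|_\gamma$ is injective, only the last case can occur. This proves (a) and (b).
\end{proof}

\subsection{Injectivity on the fibers}\label{subsec:fibers}

In the rest of this section, $f$, $B$, $\Pi$ and $\iota$ are as in Theorem \ref{thm:algebraic}(b). Thus $B|_\T$ is a homeomorphism, and $d:=\deg B=\deg f\geqslant2$. The word ``generic'' means ``with finitely many exceptions''. Our aim is to show that $\deg\Pi=1$.

The following lemma is a result of M\"uller \cite{Mul15}. We give a short proof.

\begin{lem}[M\"uller]\label{lem:Muller}
Let $G$ be a transitive permutation group on a finite set. Let $\sigma$ be an involution of this set which normalizes $G$ and has exactly one fixed point $\omega$. Then every block $\Delta$ of $G$ containing $\omega$ satisfies $\sigma(\Delta)=\Delta$.
\end{lem}

\begin{proof}
Let $x=g(\omega)\in\Delta$ with $g\in G$. Then $x$ is the only fixed point of the involution $\sigma':=g\sigma g^{-1}$. The permutation $\rho:=\sigma'\sigma$ belongs to $G$, and $\sigma\rho\sigma=\rho^{-1}$. The $\rho$-orbit of $\omega$ is therefore $\sigma$-invariant, and so has odd cardinality. It is also invariant under $\sigma'=\rho\sigma$, so it contains $x$. Write $x=\rho^k(\omega)$. Then $\rho^k(\Delta)=\Delta$, and $\sigma(x)=\rho^{-k}(\omega)\in\Delta$.
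\end{proof}

\begin{lem}\label{lem:primitive}
The map $(\Pi,B)$ is injective outside a finite set. Equivalently, $B$ is injective on generic fibers of $\Pi$, and $\Pi$ is injective on generic fibers of $B$.
\end{lem}

\begin{proof}
On each irreducible component of the curve $B(x)=B(x')$, the equality $\Pi(x)=\Pi(x')$ holds either everywhere or at finitely many points. So there is a $\tau$-invariant set $Y\subset\EC$ with finite complement such that $B$ is a covering over $Y$, the map $\iota$ is injective on $B^{-1}(Y)$, and the relation $\Pi(x)=\Pi(x')$ on the fibers of $B$ is preserved by lifting paths in $Y$.

Take $y\in Y\cap\T$. The classes of this relation in $B^{-1}(y)$ are blocks of the monodromy group of $B$. The involution $\tau$ acts on $B^{-1}(y)$. It normalizes the monodromy group, since it maps the lifts of a loop to the lifts of the reflected loop. It has exactly one fixed point $\omega$, because $B|_\T$ is bijective.

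Suppose $x\in B^{-1}(y)$ and $\Pi(x)=\Pi(\omega)$. By Lemma \ref{lem:Muller}, we also have $\Pi(\tau x)=\Pi(\omega)=\Pi(\tau\omega)$. So $\iota(x)=\iota(\omega)$ and $x=\omega$. By path lifting, all classes in all fibers over $Y$ are singletons.
\end{proof}

Recall that the \textit{exceptional set} of $B$ is its largest finite backward invariant set. It has at most two points.

\begin{lem}\label{lem:exceptional}
If the exceptional set $\mathcal E$ of $B$ is non-empty, then $\deg\Pi=1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:primitive}, $\Pi(B^{-1}(x))=f^{-1}(\Pi(x))$ for generic $x$, and by continuity for all $x$. Hence $\Pi(\mathcal E)$ is backward invariant under $f$. Then $\Pi^{-1}(\Pi(\mathcal E))$ is backward invariant under $B$, so it equals $\mathcal E$.

The set $\mathcal E$ is $\tau$-invariant. If it is not contained in $\T$, then after a M\"obius change of coordinate preserving $\T$ it is $\{0,\infty\}$. Then $B(\zeta)=c\zeta^{\pm d}$, which is not injective on $\T$. Thus $\mathcal E\subset\T$, and a whole fiber of $\Pi$ lies in $\T$. Since $\Pi|_\T$ is an embedding, this fiber is a single non-critical point.
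\end{proof}

\subsection{Rigidity of the semiconjugacy}

Let $g$ be a rational map. A non-constant holomorphic map $p:W\to\EC$ from a compact connected Riemann surface is called a \textit{$g$-cover} if there is a holomorphic \textit{lift} $\Phi:W\to W$ which satisfies $p\circ\Phi=g\circ p$ and is injective on generic fibers of $p$. For example, the identity is a $B$-cover. By Lemma \ref{lem:primitive}, if $p$ is a $B$-cover, then $\Pi\circ p$ is an $f$-cover with the same lift. A branched covering is \textit{Galois} if its deck group is transitive on fibers.

The next two lemmas adapt ideas of Pakovich \cite{Pak16}, \cite{Pak20}, who works with the corresponding orbifolds.

\begin{lem}\label{lem:Galois}
For any two $g$-covers $p_1$ and $p_2$, there is a Galois $g$-cover of the form $p=p_1\circ r_1=p_2\circ r_2$, with $r_1$ and $r_2$ holomorphic.
\end{lem}

\begin{proof}
Consider the triples consisting of a generic point $z$, an ordering of $p_1^{-1}(z)$ and an ordering of $p_2^{-1}(z)$. They form a finite covering of a punctured sphere. Fill in the punctures to get a branched covering $Z\to\EC$, possibly disconnected. A product $\Sigma$ of two symmetric groups acts simply transitively on its generic fibers. So $\Sigma$ permutes the components of $Z$ transitively, and each component $W$ is a Galois covering which factors through $p_1$ and $p_2$.

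The lifts for $p_1$ and $p_2$ send generic fibers bijectively to fibers. They induce a holomorphic self-map of $Z$ over $g$ which is injective on generic fibers. After composing with an element of $\Sigma$, it maps $W$ to itself.
\end{proof}

\begin{lem}\label{lem:bounded}
The domain of every $B$-cover is a sphere. If the exceptional set of $B$ is empty, then every $B$-cover has degree at most $\max\{60,2d^3\}$.
\end{lem}

\begin{proof}
Let $p:W\to\EC$ be a $B$-cover with lift $\Phi$. Since $\deg\Phi=d\geqslant2$, the genus of $W$ is at most one. The set $p^{-1}(\T)$ has finite positive length, and $\Phi$ maps it into itself, injectively outside a finite set. On a torus $\Phi$ would multiply flat lengths by $\sqrt d$. So $W$ is a sphere.

For the bound, we may assume by Lemma \ref{lem:Galois} that $p$ is Galois. Let $\nu(z)$ be the local degree of $p$ at the points over $z$. By the classification of finite M\"obius groups, $\nu>1$ at no more than three points, and if $\deg p>60$ then $\nu(z)\geqslant\frac12\deg p$ for some $z$. So if the bound fails, there is $z$ with $\nu(z)>d^3$.

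Let $x\in B^{-k}(z)$ with $0\leqslant k\leqslant3$. Local degrees in $p\circ\Phi^{\circ k}=B^{\circ k}\circ p$ give $\nu(z)\leqslant d^k\nu(x)$, so $\nu(x)>1$. The four increasing non-empty sets $\bigcup_{i=0}^{k}B^{-i}(z)$, $0\leqslant k\leqslant3$, thus have at most three elements. Two consecutive ones coincide, and so $z$ is exceptional.
\end{proof}

\begin{lem}\label{lem:rigidity}
We have $\deg\Pi=1$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:exceptional} and \ref{lem:bounded}, we may assume that there is a $B$-cover $p:W\to\EC$ of maximal degree. Here $W$ is a sphere. Let $\Phi$ be a lift. By Lemma \ref{lem:Galois}, $p$ is Galois, and every $B$-cover of the same degree is isomorphic to $p$. Let $H$ be the deck group of $p$.

\medskip
\textbf{Step 1} (The map $q:=\Pi\circ p$ is Galois). By Lemma \ref{lem:Galois}, there is a Galois $f$-cover $\Pi\circ p'$ with $p'=p\circ r$. Let $\Phi'$ be a lift for it. Since $\Pi\circ p'\circ\Phi'=\Pi\circ B\circ p'$, for each point $x$ there is a deck transformation $g$ of $\Pi\circ p'$ such that $p'(g\Phi'(x))=B(p'(x))$. Some $g$ works for infinitely many $x$, and hence for all $x$. Thus $p'$ is a $B$-cover with lift $g\circ\Phi'$. By maximality, $\deg r=1$. So $q$ is Galois, with a deck group $G\supset H$ such that $[G:H]=\deg\Pi$.

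\medskip
\textbf{Step 2} (A finite group of isometries). When $W$ is given the conjugate complex structure, $\tau\circ p$ is a $B$-cover of maximal degree. Hence there is an anti-holomorphic automorphism $s$ of $W$ with $p\circ s=\tau\circ p$.

For $e\in G$ we have $q\circ\Phi\circ e=q\circ\Phi$, and for $e\in Hs$ we have $p\circ\Phi\circ e=p\circ s\circ\Phi$. As in Step 1, it follows that
\[
\Phi\circ e=\theta(e)\circ\Phi
\]
for a unique $\theta(e)$ in $G$, respectively in $Hs$. The map $\theta$ is injective on each of these two finite sets, because $\Phi$ is injective on generic fibers of $q$. So $\theta^{\circ N}$ is the identity for some $N\geqslant1$, and $\Phi^{\circ N}$ commutes with the group $\widehat G$ generated by $G$ and $s$.

The group $\widehat G$ permutes the fixed points of each iterate of $\Phi^{\circ N}$. These sets are finite, and some have at least three points, so $\widehat G$ is finite. We can therefore identify $W$ with the round sphere in such a way that $\widehat G\subset O(3)$.

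\medskip
\textbf{Step 3} (Great circles). Take $x_0\in p^{-1}(\T)$. Then $p(sx_0)=p(x_0)$, so some $s'\in Hs$ fixes $x_0$. An orientation-reversing isometry of the sphere with a fixed point is the reflection in a great circle. Let $C$ be this circle for $s'$. Since $p\circ s'=\tau\circ p$, we have $p(C)\subset\T$.

Let $g\in G$. The great circles $C$ and $g^{-1}(C)$ meet at some point $x$. The points $p(x)$ and $p(gx)$ lie in $\T$ and have the same image under $\Pi$, so they are equal. Thus $h^{-1}g$ fixes $x$ for some $h\in H$. Since $\Pi$ is not critical at $p(x)\in\T$, the maps $p$ and $q$ have the same local degree at $x$. These local degrees are the orders of the stabilizers of $x$ in $H$ and in $G$. So the stabilizers coincide, and $g\in H$. Therefore $G=H$ and $\deg\Pi=1$.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

\subsection{Proof of Theorem \ref{thm:B}}

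If $\gamma$ meets $J(f)$, then $\gamma=\Pi(\T)$ for a M\"obius map $\Pi$, by Theorem \ref{thm:algebraic}(b) and Lemma \ref{lem:rigidity}. So $\gamma$ is a circle. Otherwise $\gamma$ lies in an invariant Fatou component. Since $f^{\circ n}(\gamma)=\gamma$ for all $n$, this component is not an attracting or parabolic basin. So it is a rotation domain. Being closed and invariant, the Jordan curve $\gamma$ contains a level curve, and hence equals it.

Now let $\gamma$ be a degenerate Herman ring containing an open analytic arc. The forward images of this arc cover $\gamma$, because $f|_\gamma$ is minimal. So $\gamma$ has an injective real-analytic parametrization near each of its points, possibly with vanishing derivative. In particular, the set $\Sigma$ of points near which $\gamma$ is not an embedded analytic arc is finite.

Let $x\in\gamma$ with $f(x)\notin\Sigma$. In suitable local coordinates at $x$ and $f(x)$, the map $f$ is $z\mapsto z^k$, and $\gamma$ is the real line near $f(x)$. Near $x$, the curve then lies in finitely many lines through $0$. By the identity theorem its analytic parametrization stays in one line, and by injectivity it covers a neighborhood of $0$ in that line. So $x\notin\Sigma$.

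This shows that $f(\Sigma)\subset\Sigma$. As $\gamma$ contains no periodic point, $\Sigma$ is empty. Then $\gamma$ is an analytic Jordan curve in $J(f)$, and hence a circle, contrary to the definition.\qed

\subsection{Proof of Theorem \ref{thm:A}}

We first prove the necessity. If $\mm$ is bounded, then curves of class $\mm$ are analytic, and Theorem \ref{thm:B} applies.

For the degree, let $\gamma$ be any degenerate Herman ring of $f$, with complementary disks $D_1$ and $D_2$. The number $n_{ij}$ of preimages in $D_i$ of a point of $D_j$, counted with multiplicity, does not depend on the point. Since $f|_\gamma$ is an orientation-preserving homeomorphism, the argument principle gives $n_{11}=n_{12}+1$ and $n_{22}=n_{21}+1$. So $d=1+n_{12}+n_{21}$. If $n_{12}=0$, then $f$ is a conformal automorphism of $D_1$. Then $D_1$ is an invariant simply connected Fatou component without critical points, that is, a Siegel disk bounded by $\gamma$. This is excluded. Hence $n_{12}\geqslant1$, and likewise $n_{21}\geqslant1$, so $d\geqslant3$.

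\medskip
For the sufficiency, we use the Banach space of $C^\infty$-functions $h:\R/\Z\to\C$ with finite norm
\[
\|h\|_\mm:=\sup|h|+\sup_{k\geqslant1}\frac{\sup|h^{(k)}|}{k!\,m_k^k}.
\]

\begin{thm}\label{thm:A-detail}
Let $d\geqslant3$ and $m_k\to\infty$, and let $f_\lambda$ be the family \eqref{equ:family} with $\eps$ small. There exist $\lambda\in\Lambda$, an irrational $\alpha$ and an embedding $h:\R/\Z\to\C$ with $\|h\|_\mm<\infty$, such that
\[
f_\lambda(h(t))=h(t+\alpha)\qquad\text{for all }t\in\R/\Z,
\]
and $h(\R/\Z)$ is a degenerate Herman ring of $f_\lambda$.
\end{thm}

\begin{proof}
We construct admissible marked rings $X_j=(\lambda_j,\alpha_j,\chi_j,I_j)$ and numbers $\delta_j\in(0,1)$ by induction. The ring $X_0$ is given by Lemma \ref{lem:start}. For $y\in I_j^*$, write
\[
h_{j,y}(t):=\chi_j(e^{y+2\pi\ii t})\qquad\text{and}\qquad\gamma_{j,y}:=h_{j,y}(\R/\Z).
\]

\textbf{Step 1} (The choice of $\delta_j$). Fix $y\in I_j^*$. By \eqref{equ:radial}, each of the two annuli
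\[
\{e^{\pm s}z:\ z\in\gamma_{j,y},\ 0<s<3|I_j|\}
\]
is a $2$-quasiconformal image of a round annulus of modulus $3|I_j|/(2\pi)$. So its modulus exceeds the modulus $|I_j|/(2\pi)$ of the Herman ring. Each of them separates $0$ from $\infty$ and meets the ring, but cannot be contained in it. Hence each meets the Julia set, and contains a repelling periodic point.

These two points lie on opposite sides of the compact annulus $\chi_j(\A_{I_j^*})$. At good heights we have $|D\chi_j|\leqslant11/\eps$. So both points are within distance $C|I_j|$ of every curve $\gamma_{j,y}$ with $y\in I_j^*$, where $C$ depends only on $\eps$. Repelling periodic points and winding numbers persist under small perturbations. Thus there is $\delta_j\in(0,1)$ with the following property:
\begin{itemize}
\item[$(*)_j$] If $|\lambda-\lambda_j|<\delta_j$ and $h$ is an embedding with $\sup|h-h_{j,y}|<\delta_j$ for some $y\in I_j^*$, then $\lambda\in\Lambda$, and each component of $\EC\setminus h(\R/\Z)$ contains a point of $J(f_\lambda)$ within distance $2C|I_j|$ of $h(\R/\Z)$.
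\end{itemize}

\textbf{Step 2} (The choice of $X_{j+1}$). Apply Lemma \ref{lem:shrink} to $X_j$. Along the resulting sequence, the linearizing maps converge to $\chi_j$ uniformly over a fixed neighborhood of $I_\infty^*$. Since $m_k\to\infty$, we have $\sup_k(\delta m_k)^{-k}<\infty$ for every $\delta>0$. So Cauchy's estimates turn this into convergence in $\|\cdot\|_\mm$, uniformly for heights near $I_\infty^*$. We can therefore choose an admissible $X_{j+1}$ with $I_{j+1}^*\subset I_j^*$, $|I_{j+1}|\leqslant\frac45|I_j|$ and
\[
|\lambda_{j+1}-\lambda_j|+|\alpha_{j+1}-\alpha_j|+\sup_{y\in I_{j+1}^*}\|h_{j+1,y}-h_{j,y}\|_\mm\leqslant2^{-j-2}\min_{i\leqslant j}\delta_i .
\]

\textbf{Step 3} (The limit). The compact intervals $I_j^*$ decrease to a point $y$. Let $\lambda:=\lim\lambda_j$ and $\alpha:=\lim\alpha_j$, and let $h$ be the limit of $h_{j,y}$ in the norm $\|\cdot\|_\mm$. Then $f_\lambda(h(t))=h(t+\alpha)$.

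Since $y$ is good for every $X_j$, we have $h(t)=e^{y+2\pi\ii t+U(t)}$, where $U$ is $1$-periodic and $|U'|\leqslant2\pi/10$. So $h$ is an embedding, and $\gamma:=h(\R/\Z)$ separates $0$ from $\infty$. The number $\alpha$ is irrational, as otherwise an iterate of $f_\lambda$ would be the identity.

The hypotheses of $(*)_j$ hold for all $j$. So $\lambda\in\Lambda$, and $\gamma$ is not a circle by Lemma \ref{lem:family}(b). Also, there are Julia points arbitrarily close to $\gamma$ on both sides. Hence $\gamma\cap J(f_\lambda)$ is non-empty, closed and invariant, and $\gamma\subset J(f_\lambda)$ by minimality. Finally, a rotation domain has at most two boundary components. If $\gamma$ were one of them, the domain would contain all points sufficiently close to $\gamma$ on one side, which is not the case. This proves Theorem \ref{thm:A-detail}, and with it Theorem \ref{thm:A}.
\end{proof}

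\section{Conclusion}

In this section, we treat transcendental maps and state what remains open.

\subsection{Transcendental meromorphic functions}

We use the scheme $f=u\circ v$ with $v\circ u$ preserving a circle, which was proposed for rational maps in \cite{Ere12}. For $v$ we start from Schwarz's conformal map of an ellipse onto the disk.

\begin{proof}[Proof of Theorem \ref{thm:C}]
After a similarity, $E=\Pi(\T)$, where $\Pi(\zeta):=\zeta+c/\zeta$ and $0<c<1$. Let $V$ be a conformal map from the interior of $E$ onto the unit disk. Then $W:=V\circ\Pi$ is holomorphic in $c<|\zeta|<1$ and has modulus one on both boundary circles. By repeated reflection, it extends to a meromorphic function on $\C^*$ with
\[
W(c^2\zeta)=W(\zeta)\qquad\text{and}\qquad W(c/\zeta)=W(\zeta).
\]
The map $\Pi:\C^*\to\C$ is the quotient by $\zeta\mapsto c/\zeta$. So the second identity shows that $V$ extends meromorphically to $\C$, and the first shows that $V$ is transcendental.

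The Blaschke product $Q(z):=z^2(z-3)/(1-3z)$ restricts to an orientation-preserving homeomorphism of $\T$, and has local degree three at $1$. For $t\in\R$, put
\[
f_t(z):=\Pi\big(e^{2\pi\ii t}\,Q(V(z))\big).
\]
This is a transcendental meromorphic function. On $E$ it is conjugate by $\Pi$ to the real-analytic circle homeomorphism $e^{2\pi\ii t}Q\circ W|_\T$. By continuity of the rotation number, we can choose $t$ so that it equals $\alpha$. By Yoccoz's theorem \cite{Yoc84}, a real-analytic circle homeomorphism with irrational rotation number is conjugate to the rotation.

The curve $E$ contains a critical point of $f_t$ of local degree three. If $E$ met the Fatou set, it would lie in it by minimality. A sequence of iterates tending to the identity on $E$ would then tend to the identity near $E$, which is impossible at the critical point. So $E\subset J(f_t)$. Near the critical point, $f_t$ is not injective on either side of $E$. Hence $E$ is not a boundary component of a rotation domain.
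\end{proof}

\subsection{Some problems}

The rotation number in Theorem \ref{thm:A-detail} is produced by a limit process, and we cannot prescribe it. In particular, we do not decide whether a \textit{rational} map can have a smooth degenerate Herman ring with a non-Brjuno rotation number \cite[Problem 1]{Yan22}. Theorem \ref{thm:A} suggests a finer version.

\begin{prob}
Given $\mm$, which rotation numbers occur for degenerate Herman rings of class $\mm$ of rational maps?
\end{prob}

The special form of the family \eqref{equ:family} matters mainly in Lemma \ref{lem:compare}, where both sides of the ring are compared with one quadratic Siegel disk.

\begin{prob}
Is every rational map with an invariant Herman ring a limit of maps of the same degree having a smooth degenerate Herman ring?
\end{prob}

\begin{thebibliography}{ABC04}

\bibitem[Avi03]{Avi03} A. Avila, \textit{Smooth Siegel disks via semicontinuity: a remark on a proof of Buff and Ch\'eritat}, arXiv:math/0305272, 2003.

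\bibitem[ABC04]{ABC04} A. Avila, X. Buff and A. Ch\'eritat, \textit{Siegel disks with smooth boundaries}, Acta Math. \textbf{193} (2004), 1--30.

\bibitem[Aza89]{Aza89} Yu. V. Azarina, \textit{Invariant analytic curves for entire functions}, Siberian Math. J. \textbf{30} (1989), 349--353.

\bibitem[BC07]{BC07} X. Buff and A. Ch\'eritat, \textit{How regular can the boundary of a quadratic Siegel disk be?}, Proc. Amer. Math. Soc. \textbf{135} (2007), 1073--1080.

\bibitem[BE07]{BE07} X. Buff and A. L. Epstein, \textit{From local to global analytic conjugacies}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 1073--1094.

\bibitem[Ere12]{Ere12} A. Eremenko, \textit{Invariant curves and semiconjugacies of rational functions}, Fund. Math. \textbf{219} (2012), 263--270.

\bibitem[Ere20]{Ere20} A. Eremenko, problems in \textit{Open problems session}, On Geometric Complexity of Julia Sets II, August 2020.

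\bibitem[Fat20]{Fat20} P. Fatou, \textit{Sur les \'equations fonctionnelles}, Bull. Soc. Math. France \textbf{48} (1920), 208--314.

\bibitem[Her85]{Her85} M. R. Herman, \textit{Simple proofs of local conjugacy theorems for diffeomorphisms of the circle with almost every rotation number}, Bol. Soc. Brasil. Mat. \textbf{16} (1985), 45--83.

\bibitem[Ino11]{Ino11} H. Inou, \textit{Extending local analytic conjugacies}, Trans. Amer. Math. Soc. \textbf{363} (2011), 331--343.

\bibitem[Lim23]{Lim23} W. R. Lim, \textit{A priori bounds and degeneration of Herman rings with bounded type rotation number}, arXiv:2302.07794, 2023.

\bibitem[Mil06]{Mil06} J. Milnor, \textit{Dynamics in one complex variable}, third ed., Princeton Univ. Press, 2006.

\bibitem[M\"ul15]{Mul15} P. M\"uller, \textit{Decompositions of rational functions over real and complex numbers and a question about invariant curves}, arXiv:1502.07336, 2015.

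\bibitem[Pak16]{Pak16} F. Pakovich, \textit{On semiconjugate rational functions}, Geom. Funct. Anal. \textbf{26} (2016), 1217--1243.

\bibitem[Pak20]{Pak20} F. Pakovich, \textit{On generalized Latt\`es maps}, J. Anal. Math. \textbf{142} (2020), 1--39.

\bibitem[Rit22]{Rit22} J. F. Ritt, \textit{Periodic functions with a multiplication theorem}, Trans. Amer. Math. Soc. \textbf{23} (1922), 16--25.

\bibitem[Shi87]{Shi87} M. Shishikura, \textit{On the quasiconformal surgery of rational functions}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{20} (1987), 1--29.

\bibitem[Sun26]{Sun26} H. Sun, \textit{Invariant real curves arising from semiconjugacies of rational maps}, arXiv:2611.26184, 2026.

\bibitem[Wey55]{Wey55} H. Weyl, \textit{Die Idee der Riemannschen Fl\"ache}, third ed., Teubner, Stuttgart, 1955.

\bibitem[Yan22]{Yan22} F. Yang, \textit{Rational maps with smooth degenerate Herman rings}, arXiv:2207.06770, 2022.

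\bibitem[Yoc84]{Yoc84} J.-C. Yoccoz, \textit{Il n'y a pas de contre-exemple de Denjoy analytique}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{298} (1984), 141--144.

\end{thebibliography}

\end{document}
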